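# The Φ⁴ equation on rough spaces of spectral dimension below 10/3, and stochastic homogenisation of Φ⁴₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness of the renormalised Φ⁴ equation on spaces of finite measure and spectral dimension 2 ≤ d < 10/3. We assume only upper bounds on the volume and on the heat kernel, and no regularity of the kernel. For conservative semigroups the invariant measure is unique. This gives Φ⁴ dynamics on fractals beyond the Da Prato–Debussche regime, and Φ⁴₃ with bounded measurable coefficients. As a consequence, the Φ⁴₃ dynamics and its invariant measure homogenise in every stationary, ergodic, symmetric, uniformly elliptic medium.

## 1. Introduction

### 1.1 Previous results

We study the equation
$$\partial_t\phi=(L-1)\phi-\lambda\phi^3+\infty\cdot\phi+\sqrt2\,\xi ,$$
where $\xi$ is space-time white noise and $L$ is a symmetric Markov generator.

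**Smooth geometry.** For the Laplacian on $\mathbb T^3$, Hairer [H] solved the equation locally and Mourrat–Weber [MW] globally. Smooth manifolds are treated in [BDFT, B], and regular variable coefficients in [BSS].

**Rough spaces.** The best result I know is due to H. Chen and Yang [CY]. They assume two-sided sub-Gaussian heat kernel bounds with exponents $d_h,d_w$, and a $\Theta$-Hölder kernel with $\Theta>d_h-d_w$. With $d=2d_h/d_w$, they obtain local solutions for $d<14/5$. For $d<8/3$ they obtain global solutions and at least one invariant measure. The condition on $\Theta$ excludes even the product of two Sierpiński gaskets. They note that rebuilding regularity structures on such spaces would need new ideas.

**Oscillating media.** Y. Chen–Xu [CX] and Hairer–Singh [HS] treat homogenisation of Φ⁴₃ for periodic coefficients that are at least Hölder continuous. Clozeau–Singh [CS] describe their two-dimensional theory for regular random coefficients as a "step-0" towards stochastic homogenisation of singular SPDEs. To my knowledge, both stochastic homogenisation of Φ⁴₃ and its well-posedness for measurable coefficients were open.

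### 1.2 Setting

Let $(M,\mu)$ be a standard Borel space with a finite measure. Let $L$ be self-adjoint on $L^2(M)$, with $e^{tL}$ sub-Markovian. Suppose that $P_t=e^{t(L-1)}$ has a symmetric measurable kernel $p_t$ satisfying the Chapman–Kolmogorov equation.

**Assumption (H).** There are a symmetric measurable $D:M^2\to[0,\infty)$ and constants $d,\Lambda,\Lambda_\nu$ such that
$$D(x,z)\le\Lambda\big(D(x,y)+D(y,z)\big),\qquad \mu(M)\le\Lambda,\qquad \mu\{D(x,\cdot)\le r\}\le\Lambda r^{d/2},$$
$$p_t(x,y)\le\Lambda_\nu\,t^{-d/2}\big(1+D(x,y)/t\big)^{-\nu}\qquad\text{for all }0<t\le1\text{ and all }\nu>0 .$$

The following examples satisfy (H).

- Every space in [CY], with $D=\mathrm{dist}^{d_w}$.
- Products of spaces satisfying (H), with $D=D_1+D_2$ and $d=d_1+d_2$. By the kernel bounds in [Ba], this includes the product of two gaskets ($d\approx2.73$) and the Vicsek set times $\mathbb T^2$ ($d\approx3.19$).
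- $L_A=\mathrm{div}(A\nabla)$ with $A$ symmetric, measurable, bounded and uniformly elliptic, on $\mathbb T^3$ or on any bounded open subset of $\mathbb R^3$ with Dirichlet conditions. Here $d=3$, and the constants depend on $A$ only through its ellipticity bounds [Dv].

Put $C_\tau=\int_\tau^\infty p_r\,dr$. For $0<\delta\le1$ define the usual two counterterms
$$c_1^\delta(x)=C_{2\delta}(x,x),\qquad c_2^\delta(x)=\int_0^\infty\!\!\int_M p_\tau(x,y)\,C_{\tau+2\delta}(x,y)^2\,dy\,d\tau .$$
Fix $\lambda>0$ and a two-sided cylindrical Wiener process $W$ on $L^2(M)$. Let $\phi^\delta$ be the mild solution of
$$d\phi^\delta=\big[(L-1)\phi^\delta-\lambda(\phi^\delta)^3+(3\lambda c_1^\delta-18\lambda^2c_2^\delta)\phi^\delta\big]dt+\sqrt2\,P_\delta\,dW. \tag{1.1}$$
Let $X_t=\sqrt2\int_{-\infty}^tP_{t-s}\,dW_s$ and $X^\delta=P_\delta X$.

From now on $2\le d<10/3$. Fix $a$ with $\max\{\frac{d-2}4,\frac3{10}\}<a<\frac13$. Let $E$ be the completion of $L^\infty(M)$ in the norm
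$$\|f\|_{-a}=\sup_{0<r\le1}r^a\|P_rf\|_\infty .$$
A function on $E$ is called *increasing* if its restriction to $L^\infty$ is increasing.

### 1.3 New results

**Theorem 1.** Assume (H) with $2\le d<10/3$.

1. Let $\phi^\delta_0\in L^\infty$ converge to $\phi_0$ in $E$. For every $T$, $\phi^\delta$ converges in probability in $C([0,T];E)$ as $\delta\to0$. The limit $\phi$ depends only on $\phi_0$ and $W$, and is a Feller Markov process on $E$.
2. For all $p,T<\infty$, and uniformly in $\phi_0$,
$$\mathbb E\sup_{0<t\le T}\big(t^{1/2}\|\phi_t-X_t\|_\infty\big)^p\le C_{p,T}.$$
3. There is an invariant probability measure $\pi$. If $e^{tL}1=1$, it is unique, and
$$|\mathbb EF(\phi_t)-\pi(F)|\le Ce^{-ct}$$
for every $\phi_0$ and every continuous increasing $F:E\to[0,1]$.

The constants depend on $(M,L)$ only through the constants in (H).

**Theorem 2.** Let $A_n,A$ be symmetric measurable coefficient fields on $\mathbb T^3$ with common ellipticity bounds. Suppose that $(1-L_{A_n})^{-1}\to(1-L_A)^{-1}$ strongly in $L^2$. Start all equations from the same $\phi_0\in L^\infty$, with the same $W$. Then, for every sequence $\delta_n\to0$,
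$$\phi^{A_n}\to\phi^A\quad\text{and}\quad\phi^{A_n,\delta_n}\to\phi^A\qquad\text{in probability in }C([0,T];H^{-1}).$$
Moreover $\pi^{A_n}\to\pi^A$ weakly on $H^{-1}$.

**Corollary 3 (stochastic homogenisation).** Let $A$ be a stationary, ergodic, symmetric, bounded, uniformly elliptic random field on $\mathbb R^3$, independent of $W$. Restrict $A(\cdot/\varepsilon)$ to $[0,1)^3\cong\mathbb T^3$. For almost every realisation, the conclusions of Theorem 2 hold as $\varepsilon\to0$, with the constant homogenised matrix $\bar A$ as the limit.

For constant $\bar A$ the counterterms are constants, and (1.1) is the usual approximation of Φ⁴₃ with a Gaussian mollifier.

The value $10/3$ is where power counting calls for a third counterterm, and I do not treat $10/3\le d<4$. Theorem 2 is qualitative. Unlike the periodic theory of [HS], it does not allow time-dependent or non-symmetric coefficients.

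### 1.4 Method

The starting point is the idea of Chen–Xu [CX] of measuring regularity by the operator itself (see also [BB]). Their key estimate [CX, Proposition 2.7] writes the high-frequency part of a product of two $L$-smooth functions as an average of a product of *two* increments. They bound each increment by a Lipschitz estimate on the heat kernel.

That estimate is unavailable here. But after integration, a product of two increments is controlled by the Dirichlet form, which needs no regularity. This yields the one cancellation we need (Section 3).

We then never multiply distributions. The noise enters only through six random multilinear operators on $L^\infty$ built from $P_t$ (Section 4), which we sew together in time (Section 5).

Several other ideas are borrowed:

- operator-valued iterated integrals, from Gubinelli–Tindel [GT];
- the sewing argument, from Davie [Da];
- combining scaling with the maximum principle, from Moinat–Weber [MoW];
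- ergodicity through order preservation, from Butkovsky–Scheutzow [BS].

## 2. Preliminaries

Put $Q=1+d/2<8/3$. Fix
$$\max\{\tfrac{d-2}4,\tfrac3{10}\}<b'<b<a,$$
and then fix $\kappa>0$ small in terms of these numbers.

Write $q_t(x,y)=t^{-d/2}(1+D(x,y)/t)^{-\nu}$. A bound $|k|\lesssim q_t$ is understood to hold for every $\nu$. By (H),
$$\int q_t(x,y)\,dy\lesssim1,\qquad \int q_s(x,w)q_t(w,y)\,dw\lesssim q_t(x,y)\quad(s\le t).$$
Taking geometric means gives, for each $0<\vartheta<1$,
$$|k|\lesssim q_t\ \text{ and }\ |k|\lesssim\beta t^{-d/2}\quad\Longrightarrow\quad|k|\lesssim\beta^\vartheta q_t. \tag{2.1}$$
Since $\|p_t(x,\cdot)\|_2^2=p_{2t}(x,x)$, the spectral theorem gives
$$|P_t(1-P_\varepsilon)(x,y)|\lesssim\varepsilon t^{-Q}\qquad(t\le1). \tag{2.2}$$
By (2.1), this kernel is also $\lesssim(\varepsilon/t)^\kappa q_t$ when $\varepsilon\le t$.

The covariance of the linear solution is
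$$\mathbb E\,X^{\delta}_t(x)X^{\delta'}_{t'}(y)=C_{|t-t'|+\delta+\delta'}(x,y).$$
We have $p_r\lesssim(r+D)^{-d/2}$ for $r\le1$ and $p_r\lesssim e^{-r}$ for $r\ge1$. Also $d/2<1+2b'-\kappa$. With $\varrho=1\wedge(\tau+D)$, integration gives
$$C_\tau\lesssim e^{-\tau}\varrho^{-2b'},\qquad 0\le C_\tau-C_{\tau+\delta}\lesssim\delta^\kappa e^{-\tau}\varrho^{-2b'}. \tag{2.3}$$

We identify $f\in E$ with the family $(P_rf)_{r>0}$. The norm $\|\cdot\|_{-b}$ is defined like $\|\cdot\|_{-a}$.

**Lemma 4.** The space $E$ is separable, and sets bounded in $\|\cdot\|_{-b}$ are relatively compact in $E$. Moreover $X^\delta\in C([0,T];L^\infty)$, and all moments of
$$\sup_{0\le t\le T}\|X_t\|_{-b}\qquad\text{and}\qquad\delta^{-\kappa}\sup_{0\le t\le T}\|X_t-X^\delta_t\|_{-a}$$
are bounded.

*Proof.* We have
$$\|(1-P_\varepsilon)f\|_{-a}\lesssim\varepsilon^\kappa\|f\|_{-b}. \tag{2.4}$$
Indeed, for $r\le2\varepsilon$ use $r^{a-b}\lesssim\varepsilon^\kappa$. For $r>2\varepsilon$ use $\|(1-P_\varepsilon)P_{r/2}\|_{\infty\to\infty}\lesssim(\varepsilon/r)^\kappa$. The operator $P_\varepsilon$ is compact on $L^\infty$, since it factors through a Hilbert–Schmidt operator. The first two claims follow.

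By (2.3), $X^r_t(x)$ has variance $\lesssim r^{-2b'}$, and $X^r_t(x)-X^r_s(x)$ has variance $\lesssim|t-s|^\kappa r^{-2b'}$. Apply Kolmogorov's criterion in $L^p(M)$, and then $\|P_r\|_{p\to\infty}\lesssim r^{-d/2p}$. This shows that $X^{2r}$ is continuous in $L^\infty$, and that $\sup_t\|X^{2r}_t\|_\infty$ has $L^p(\Omega)$ norm $\lesssim r^{-b'-d/2p}$. Take $p$ large, sum over dyadic $r$, and use (2.4). ∎

## 3. The renormalised sunset kernel

Let $S_\tau(x,y)$ be symmetric in $x,y$, with $0\le S_\tau\le\tau^{-4b}$. Let $\Sigma_\tau$ be the operator with kernel $p_\tau S_\tau$, and let $\sigma_\tau$ be multiplication by $\Sigma_\tau1$. Define the symmetric operators
$$R^\tau_t=\int_0^{(t-\tau)_+}P_{t-\tau-r}\Sigma_\tau P_r\,dr-\int_0^tP_{t-r}\sigma_\tau P_r\,dr,\qquad R_t=\int_0^\infty R_t^\tau\,d\tau .$$

**Proposition 5.** For $0<\varepsilon\le t\le1$, the kernels satisfy
$$|R_t|\lesssim t^{2-4b}q_t,\qquad |R_t(1-P_\varepsilon)|+|(1-P_\varepsilon)R_t|\lesssim(\varepsilon/t)^\kappa t^{2-4b}q_t .$$

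*Proof.* Both integrands in $R_t^\tau$ have kernels between $0$ and $\tau^{-4b}p_t$. Hence
$$|R^\tau_t|\le t\,\tau^{-4b}p_t. \tag{3.1}$$
Since $1/Q>3/8$, we also have
$$\int_0^t\min(t^{-d/2},\,s\,r^{-Q})\,dr\lesssim t^{1-d/2}(s/t)^{3/8}\qquad(s\le t). \tag{3.2}$$

Let $\tau<t$ and $r+r'=t-\tau$. Put $G=p_{r'}(x,\cdot)$ and $F=p_r(\cdot,y)$. By the symmetry of $\Sigma_\tau$, the difference of the two integrands at $(x,y)$ is
$$-\frac12\iint\Sigma_\tau(w,w')\big(G(w)-G(w')\big)\big(F(w)-F(w')\big)\,dw\,dw'+\langle(1-P_\tau)G,\sigma_\tau F\rangle. \tag{3.3}$$
The first term contains the product of two increments. Since $P_\tau1\le1$, the spectral theorem gives
$$\frac12\iint p_\tau(w,w')\big(F(w)-F(w')\big)^2\le\langle F,(1-P_\tau)F\rangle\le\frac\tau r\,p_r(y,y)\lesssim\tau r^{-Q}.$$
The same holds for $G$, with $r'$ in place of $r$. For the second term,
$$\|(1-P_\tau)G\|_2\|F\|_2\lesssim(\tau/r')(rr')^{-d/4}.$$
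By Cauchy–Schwarz, (3.3) is therefore $O(\tau^{-4b}\tau(r\wedge r')^{-Q})$. It is also $O(\tau^{-4b}t^{-d/2})$.

The remaining range $t-\tau<r<t$ contributes $O(\tau^{1-4b}t^{-d/2})$. By (3.2), and by (3.1) when $\tau\ge t$,
$$|R_t^\tau|\lesssim\tau^{-4b}t^{1-d/2}(1\wedge\tau/t)^{3/8}. \tag{3.4}$$
Now (2.1) with $\vartheta=8/9$ gives $|R_t^\tau|\lesssim t\,\tau^{-4b}(1\wedge\tau/t)^{1/3}q_t$. Since $1<4b<4/3$, integration in $\tau$ proves the first bound.

For the second, compose each integrand on the right with $1-P_\varepsilon$. Then (2.2) and (3.2) give
$$|R_t^\tau(1-P_\varepsilon)|\lesssim\tau^{-4b}t^{1-d/2}(\varepsilon/t)^{3/8}.$$
This kernel also obeys (3.4). Take the geometric mean with weights $1/9$ and $8/9$, and integrate in $\tau$. This gives $|R_t(1-P_\varepsilon)|\lesssim t^{2-4b-d/2}(\varepsilon/t)^{1/24}$. Conclude by (2.1) and the symmetry of $R_t$. ∎

From now on $\Sigma=\Sigma^\delta$ and $R=R^\delta$ are defined with $S_\tau=C_{\tau+2\delta}^2$. Then $\int_0^\infty\sigma_\tau\,d\tau=c_2^\delta$. By (2.3) and linearity in $S$, Proposition 5 applies uniformly to $R^\delta$, and to $\delta^{-\kappa}(R^{\delta'}-R^{\delta})$ for $\delta'\le\delta$.

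## 4. Six random operators

In this section and the next, we drop the index $\delta$ where possible. Put $X_2=X^2-c_1$ and $X_3=X^3-3c_1X$. Then $u=\phi^\delta-X^\delta$ solves
$$\partial_tu=(L-1)u-\lambda(u^3+3Xu^2+3X_2u+X_3)-18\lambda^2c_2(u+X). \tag{4.1}$$
The coefficients are bounded on bounded time intervals. Since $P_t$ preserves positivity, (4.1) obeys the comparison principle. Comparison with large constants gives global solutions for real bounded data.

Let $\Phi_{s,t}$, or $\Phi_I$ for $I=[s,t]$, be the flow of (4.1). Its Taylor series in $\lambda$ has the form
$$\sum_{n\ge0}\ \sum_{k=0}^{2n+1}\lambda^nK_I^{n,k}(f),$$
where $K_I^{n,k}$ is a homogeneous polynomial of degree $k$ in $f$. For $n=0$ the only term is $K_I^{0,1}=P_{|I|}$. We write $\|K_I^{n,k}\|$ for the norm of the associated symmetric $k$-linear map on complex $L^\infty$.

Define the *weight*
$$w(n,k)=n-(2n+1-k)a,$$
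and let $w_b$ be the same expression with $b$ in place of $a$. Put
$$\mathcal T=\{(1,0),(1,1),(1,2),(2,0),(2,1),(3,0)\}.$$
Take $T\in\mathbb N$. Dyadic intervals always lie in $[0,T]$ and have length at most one.

**Proposition 6.** With suprema over $(n,k)\in\mathcal T$ and dyadic $I$, set
$$N_\delta=1+\sup|I|^{-w(n,k)}\|K_I^{n,k,\delta}\|,\qquad \Delta_{\delta,\delta'}=\sup\|K_I^{n,k,\delta}-K_I^{n,k,\delta'}\|.$$
All moments of $N_\delta$ and of $\delta^{-\kappa/4}\Delta_{\delta,\delta'}$ are bounded uniformly in $0<\delta'\le\delta\le1$.

The proof takes six steps. By stationarity it suffices to estimate $K_I$ for $I=[0,h]$, $h\le1$.

### Step 1. Reduction to second moments

For a random $k$-linear map $G$ with kernel $G(x;y)$, $y\in M^k$, put
$$[G]=\sup_x\int_{M^k}\big(\mathbb E\,G(x;y)^2\big)^{1/2}dy .$$
We will show, for $G=K^{n,k}_{[0,h]}$ and $\varepsilon\le h$, that
$$[G]\lesssim h^{w_b},\qquad[(1-P_\varepsilon)G]\lesssim(\varepsilon/h)^{\kappa/2}h^{w_b},\qquad[G^\delta-G^{\delta'}]\lesssim(\delta/h)^{\kappa/2}h^{w_b}. \tag{4.2}$$

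These bounds imply the proposition. With $\varepsilon_j=2^{-j}h$, use the Littlewood–Paley decomposition adapted to $L$:
$$G=P_hG+\sum_{j\ge1}P_{\varepsilon_j}(1-P_{\varepsilon_j})G .$$
We have $\|P_\varepsilon\|_{p\to\infty}\lesssim\varepsilon^{-d/2p}$. Minkowski's inequality and Gaussian hypercontractivity then give
$$(\mathbb E\|G\|^p)^{1/p}\lesssim h^{-d/2p}[G]+\sum_{j\ge1}\varepsilon_j^{-d/2p}[(1-P_{\varepsilon_j})G].$$
For $d/2p<\kappa/4$ this is $\lesssim h^{w_b-\kappa}$.

For $G^\delta-G^{\delta'}$, use $[P_\varepsilon G]\le[G]$ and the geometric mean of the last two bounds in (4.2). The result is $\delta^{\kappa/4}h^{w_b-\kappa}$.

On $\mathcal T$ we have $w_b-w\ge a-b>\kappa$. So for large $p$ the required $p$-th moments can be summed over all dyadic intervals.

### Step 2. Removing the sunsets

Write $(k*F)(t)=\int_0^tk_{t-r}F_r\,dr$ and $\mathcal IF=P*F$. Put
$$g_t=P_tf,\qquad Y=\mathcal IX_3,\qquad Z=\mathcal I(X_2Y-6c_2X).$$
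Picard iteration of (4.1) gives, at time $h$,
$$K^{1,0}=-Y,\qquad K^{1,1}=-3\mathcal I(X_2g),\qquad K^{1,2}=-3\mathcal I(Xg^2),\qquad K^{1,3}=-\mathcal I(g^3),$$
$$K^{2,0}=3Z,\qquad K^{2,1}=9\,\mathcal I\big(X_2\mathcal I(X_2g)-2c_2g\big)+6\,\mathcal I(XYg),$$
$$K^{3,0}=-9\,\mathcal I(X_2Z-2c_2Y)-3\,\mathcal I(XY^2).$$

View each iterated integral as a tree with root $(h,x)$. Each $\mathcal I$ contributes an integration vertex and a *$P$-edge* pointing towards the root. Each $g$ contributes a $P$-edge from a leaf $(0,y)$.

Expand the products of Wick powers by Wick's formula. A *sunset* is a pair of contractions joining the two ends of a $P$-edge. Let $\{\cdot\}^\circ$ denote the sum of the terms that contain no sunset.

Put $U=\mathcal I(\Sigma*X-c_2X)$. Since $R=P*\Sigma*P-P*c_2P$, we obtain
$$\begin{aligned}Z&=\{\mathcal I(X_2Y)\}^\circ+6U,\\ \mathcal I\big(X_2\mathcal I(X_2g)-2c_2g\big)&=\{\mathcal I(X_2\mathcal I(X_2g))\}^\circ+2Rf,\\ \mathcal I(X_2Z-2c_2Y)&=\{\mathcal I(X_2\mathcal I(X_2Y))\}^\circ+2R*X_3+6\,\mathcal I(X_2U).\end{aligned}$$
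In the last line the two possible sunsets cannot occur together, because the middle vertex carries only two factors of $X$. The other trees contain no sunsets.

Proposition 5 gives (4.2) for $Rf$.

### Step 3. The Gaussian field $U$

Insert $X_r=P_rX_0+\sqrt2\int_0^rP_{r-s+\delta}\,dW_s$ into the definition of $U$. This gives
$$U_t(x)=\sqrt2\int_{-\infty}^t\langle P_\delta k(t-s),dW_s\rangle,\qquad k(r)=P_{(r-t)_+}\big(R_{r\wedge t}(x,\cdot)\big).$$
By Proposition 5, for $t\le h$,
$$\|k(r)\|_1\lesssim e^{-r}(r\wedge h)^{2-4b},\qquad\|k(r)\|_\infty\lesssim(r\wedge h)^{2-4b}(r\wedge1)^{-d/2}. \tag{4.3}$$
The field $X$ has a representation of the same form, with $\|k(r)\|_1\le e^{-r}$.

Put $\tilde U=h^{4b-2}U$. In the Itô isometry, use the $L^\infty$ bound on one factor and the $L^1$ bound on the other. For $V\in\{X,\tilde U\}$ and $t,t'\in[0,h]$ this gives
$$|\mathbb E\,\tilde U_t(x)V_{t'}(x')|\lesssim h^{4b-2}\int_0^\infty(r\wedge h)^{2-4b}(r\wedge1)^{-1-2b}e^{-r}\,dr\lesssim h^{-2b}. \tag{4.4}$$
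The integral converges at $0$ because $b<1/3$.

Now replace $R$ by $R(1-P_\varepsilon)$ or $(1-P_\varepsilon)R$, for any $\varepsilon>0$. Then (4.3) holds with $\varepsilon^\kappa(r\wedge h)^{2-4b-\kappa}$ in place of $(r\wedge h)^{2-4b}$. This follows from Proposition 5 when $\varepsilon\le r\wedge t$, and from contractivity otherwise. So (4.4) gains a factor $(\varepsilon/h)^\kappa$.

In particular, dropping the mollifiers $P_\delta,P_{\delta'}$ changes the covariance in (4.4) by $O((\delta/h)^\kappa h^{-2b})$. So does replacing $R^\delta$ by $R^{\delta'}$. Hence the same error bound holds when $\delta$ is changed to $\delta'$ in either field.

These estimates prove (4.2) for $U$, with $w_b(2,0)=2-5b$.

### Step 4. A power-counting lemma

On $[0,h]\times M$ use the quasi-distance and measure
$$|z-z'|=\frac{|t-t'|+D(x,x')}h,\qquad dz=h^{-Q}\,dt\,\mu(dx).$$
Balls of radius $r$ have measure $\lesssim r^Q$. The next lemma is a version of Weinberg's theorem [W].

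**Lemma 7.** Consider a finite multigraph without loops, with edge exponents $\alpha_e\ge0$. One vertex $o$ is pinned. A second vertex $\bar o$ may be pinned, at distance at least $1$ from $o$. The other vertices are *free*. Suppose that
$$\deg S:=Q(|S|-1)-\sum_{e\subset S}\alpha_e>0$$
for every vertex set $S$ with $|S|\ge2$ that does not contain both $o$ and $\bar o$. Then, for $\nu>Q$, with $|e|$ the length of $e$,
$$\int\prod_e(1\wedge|e|)^{-\alpha_e}\prod_{v\text{ free}}(1+|z_v-z_o|)^{-\nu}\,dz_v\lesssim1 .$$

*Proof.* Choose $0<\beta<Q$ with $\sum_{e\subset S}\alpha_e\le\beta(|S|-1)$ for all these $S$. Choose $r_0<1$ so small that no chain of vertices with steps at most $r_0$ can join $o$ to $\bar o$.

Given the positions, let $\mathcal F$ be a minimal spanning forest of the graph of pairs at distance at most $r_0$. For $r\le r_0$, the edges of $\mathcal F$ of length at most $r$ span the components of the graph of pairs at distance at most $r$. Applying the choice of $\beta$ to each component gives
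$$\sum_{|e|\le r}\alpha_e\le\beta\,\#\{e\in\mathcal F:|e|\le r\}.$$
Integrate against $dr/r$ over $(0,r_0)$ and exponentiate. This yields $\prod_e(1\wedge|e|)^{-\alpha_e}\lesssim\prod_{e\in\mathcal F}|e|^{-\beta}$.

Root each tree of $\mathcal F$, at its pinned vertex if it has one, and integrate from the leaves. Each edge contributes $O(1)$ since $\beta<Q$. Each free root contributes $O(1)$ since $\nu>Q$. There are finitely many possible forests. ∎

### Step 5. The graphs with at most one leaf

Let $G$ be the sunset-free part of one of the trees in Step 2, with $n$ integration vertices and $k\in\{0,1\}$ leaves. Then $\mathbb E\,G(x;y)^2$ is a finite sum of graph integrals.

Each graph consists of two copies of the tree, glued at $o=(h,x)$ and, if $k=1$, at $\bar o=(0,y)$. It has $2n$ free vertices, $2(n+k)$ $P$-edges and $2n+1-k$ covariance edges. It has no loops and no sunsets. A $P$-edge and a covariance edge are bounded respectively by constants times
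$$h^{-d/2}|e|^{-d/2}(1+|e|)^{-\nu}\qquad\text{and}\qquad h^{-2b}(1\wedge|e|)^{-2b}.$$

For $(1-P_\varepsilon)G$, only the two edges at $o$ change. By Section 2, the kernel of $(1-P_\varepsilon)P_\tau$ is $\lesssim(\varepsilon/\tau)^\kappa q_\tau$ for $\varepsilon\le\tau$, and $\lesssim q_\tau+q_\varepsilon$ for $\varepsilon>\tau$. In both cases it is
$$\lesssim(\varepsilon/h)^\kappa h^{-d/2}|e|^{-d/2-\kappa}(1+|e|)^{-\nu}.$$

We check the hypothesis of Lemma 7, including this extra $\kappa$ at $o$. Split the exponent of each edge between its two halves. The outgoing half of a $P$-edge receives $s=d/2-b$, the two half-edges at $o$ receive $b+\kappa$, and every other half-edge receives $b$. A free vertex has one outgoing half-edge and three others, so its total is $Q-(1-2b)$.

Let $S$ contain $m$ free vertices. Among the half-edges at $S$ whose edge joins $S$ to its complement, let $i$ be outgoing and let $j$ be the number of the others.

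*Case 1: $S$ contains no pinned vertex.* Then $m\ge2$, $i\ge1$, $i+j$ is even, and
$$\deg S=m(1-2b)+is+jb-Q .$$

- If $i\ge2$, then $\deg S\ge1+d/2-6b>0$.
- If $i=1$ and $j\ge3$, then $\deg S\ge1-2b>0$.
- If $i=j=1$ and $m\ge3$, then $\deg S\ge2-6b>0$.
- If $i=j=1$ and $m=2$, the two vertices are joined by one $P$-edge and two covariance edges. This is a sunset, and does not occur.

*Case 2: $o\in S$ and $\bar o\notin S$.* If $m=1$, there is at most one edge in $S$, and $\deg S\ge1-\kappa$. If $m\ge2$, then
$$\deg S\ge m(1-2b)-2b-2\kappa\ge2-6b-2\kappa>0 .$$

*Case 3: $\bar o\in S$ and $o\notin S$.* The two edge-disjoint paths from $\bar o$ to $o$ force $i\ge2$. Hence $\deg S\ge m(1-2b)-2s+is>0$.

Every vertex is joined to $o$ by $P$-edges. Their decay supplies the factors $(1+|z_v-z_o|)^{-\nu}$ in Lemma 7, and also any power of $(1+D(x,y)/h)^{-1}$. The total power of $h$ is
$$2nQ-(n+k)d-2b(2n+1-k)=2w_b(n,k)-kd .$$
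Thus $(\mathbb E\,G(x;y)^2)^{1/2}\lesssim h^{w_b}q_h(x,y)^k$, with an extra factor $(\varepsilon/h)^\kappa$ for $(1-P_\varepsilon)G$.

The quantity $\mathbb E(G^\delta-G^{\delta'})^2$ is a sum of differences of the same graph integrals. Change one edge at a time. By (2.3), each change gains $\delta^\kappa$. This proves (4.2) for these terms.

The same argument covers $R*X_3$ and $\mathcal I(X_2U)$. By Proposition 5, $h^{4b-2}R$ satisfies the bounds used for a $P$-edge at $o$. By Step 3, covariances involving $\tilde U$ satisfy the bounds used for a covariance edge. In both cases a change of $\delta$ gains $(\delta/h)^\kappa$. Finally,
$$X_2\tilde U=\;:\!X^2\tilde U\!:+\;2\,\mathbb E[X\tilde U]\,X,$$
and the factor $\mathbb E[X\tilde U]$ is $O(h^{-2b})$. So both terms obey the estimates for $Y$, multiplied by $h^{2-4b}$. The resulting exponent is $3-7b=w_b(3,0)$.

### Step 6. The term with two leaves

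The kernel of $\mathcal I(Xg^2)$ is
$$\int_0^h\!\!\int p_{h-r}(x,w)X_r(w)p_r(w,y)p_r(w,z)\,dw\,dr .$$
Treating $r\le h/2$ and $r>h/2$ separately, the quasi-triangle inequality gives
$$\int p_{h-r}(x,w)p_r(w,y)p_r(w,z)\,dw\lesssim q_h(x,y)\,q_r(y,z).$$
With $|(1-P_\varepsilon)P_{h-r}|$ in place of $p_{h-r}$, there is an extra factor $(\varepsilon/(h-r))^\kappa$.

Bound the covariance of $X$ by $C|r-r'|^{-2b}$, which is integrable. For $s=2^{-j}h$, the range $r\in[s/2,s]$ then contributes $\lesssim s^{1-b}q_h(x,y)q_s(y,z)$ to the $L^2(\Omega)$ norm. Integrating in $y,z$ and summing over $j$ gives $h^{1-b}$.

The same computation gains $(\varepsilon/h)^\kappa$ and $\delta^{\kappa/2}$ in the other two bounds of (4.2). Proposition 6 is proved. ∎

## 5. Pathwise theory

Fix a realisation of (4.1) and a number $N\ge N_\delta$. The estimates below depend on the realisation and on $\delta$ only through $N$. A *second system* is another such realisation, with the same $L$ and $N$, whose operators satisfy $\|K_I-K'_I\|\le\eta$ on $\mathcal T$ for all dyadic $I$.

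Put $\gamma=1-3a\in(0,\frac1{10})$. Then
$$3w(n,k)=(n+k-1)+(2n+1-k)\gamma .$$
For $n\ge1$ and $k\le2n+1$ it follows that $\gamma\le w<1$ on $\mathcal T$, that $w(1,3)=1$, and that $w\ge1+\gamma$ in all other cases. Define
$$\Xi_I=\sum_{w(n,k)\le1}\lambda^nK_I^{n,k},\qquad\theta(h,\rho)=h\rho^2+N\sum_{(n,k)\in\mathcal T}h^{w(n,k)}\rho^{k-1}.$$
Let $B_\rho$ be the closed ball of radius $\rho$ in complex $L^\infty$. In this section $\|\cdot\|$ is the supremum norm.

**Lemma 8.** There are $\theta_0,C>0$, depending only on $a$ and $\lambda$, with the following property. Let $J$ be dyadic of length $h$, and let $\theta=\theta(h,\rho)\le\theta_0$. Let $s\le t$ be dyadic rationals in $J$, and put $\ell=(t-s)/h$. Then $\Phi_{s,t}$ is defined on $B_\rho$, and on that ball:

1. $\|\Phi_If-\Xi_If\|\le C\theta^2\rho\,\ell^{1+\gamma}$ if $I=[s,t]$ is dyadic.
2. $\|\Phi_{s,t}f-P_{t-s}f\|\le C\theta\rho\,\ell^\gamma$ and $\mathrm{Lip}(\Phi_{s,t}-P_{t-s})\le C\theta$.
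3. For a second system, $s=\min J$ and any integer $j\ge0$,
$$\|\Phi_{s,t}f-\Phi'_{s,t}f\|\le C\rho\,2^{-j\gamma}+C2^j(1+\rho)^2\eta .$$

*Proof.* (1) For dyadic $I\subset J$ of length $\ell h$, every term of $\Xi_I$ with $n\ge1$ satisfies $\|K_I^{n,k}\|\le\theta\ell^w\rho^{1-k}$. So on $B_{2\rho}$,
$$\|\Xi_If-P_{|I|}f\|\le C_1\theta\rho\,\ell^\gamma,\qquad\mathrm{Lip}\,\Xi_I\le1+C_1\theta. \tag{5.1}$$

Let $I_-,I_+$ be the left and right halves of $I$. Compare Taylor coefficients in $\Phi_I=\Phi_{I_+}\circ\Phi_{I_-}$. This writes $K_I^{n,k}$ as the sum of the compositions
$$K_{I_+}^{n_0,k_0}\big[K_{I_-}^{n_1,k_1}f,\dots,K_{I_-}^{n_{k_0},k_{k_0}}f\big],\qquad n=\sum_{i\ge0}n_i,\quad k=\sum_{i\ge1}k_i .$$
The weights of the factors are nonnegative and add up to $w(n,k)$. Therefore $\Xi_{I_+}\circ\Xi_{I_-}-\Xi_I$ is a finite sum of compositions of total weight greater than $1$, hence at least $1+\gamma$. Each of them has at least two factors with $n_i\ge1$. Enlarging $C_1$, we obtain on $B_{2\rho}$
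$$\|\Xi_{I_+}\Xi_{I_-}f-\Xi_If\|\le C_1\theta^2\rho\,\ell^{1+\gamma}. \tag{5.2}$$

Put $\rho_j=(2-2^{-j\gamma})\rho$ and $C_2=2C_1/(1-2^{-\gamma})$. We claim that for $|I|=2^{-j}h$, the map $\Phi_I$ is defined on $B_{\rho_j}$ and satisfies there
$$\|\Phi_If-\Xi_If\|\le e_j:=C_2\theta^2\rho\,2^{-j(1+\gamma)}.$$

The claim holds for all large $j$, depending on the realisation. Indeed, $\Xi_I$ consists of the first Picard iterate of (4.1) and terms with at least two time integrals. Since the coefficients are bounded, $\Phi_I-\Xi_I=O(|I|^2)$ on $B_{2\rho}$.

Assume the claim at level $j+1$. For small $\theta_0$, it and (5.1) show that $\Phi_{I_-}$ and $\Xi_{I_-}$ map $B_{\rho_j}$ into $B_{\rho_{j+1}}$. Write
$$\Phi_I-\Xi_I=(\Phi_{I_+}-\Xi_{I_+})\Phi_{I_-}+(\Xi_{I_+}\Phi_{I_-}-\Xi_{I_+}\Xi_{I_-})+(\Xi_{I_+}\Xi_{I_-}-\Xi_I).$$
Its norm is at most $(2+C_1\theta)e_{j+1}+C_1\theta^2\rho2^{-j(1+\gamma)}$. For small $\theta_0$ this is at most $e_j$. Downward induction proves (1).

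(2) We have $\theta(h,c\rho)\le c^2\theta(h,\rho)$ for $c\ge1$. After decreasing $\theta_0$, we may therefore use (1) and (5.1) on $B_{3\rho}$.

Write $[s,t]$ as a concatenation of dyadic intervals, with at most two of each length. Apply the estimates in succession and use that $P$ is a contraction. A trajectory starting in $B_{2\rho}$ stays in $B_{3\rho}$, and it deviates from the linear flow by at most $C\theta\rho\ell^\gamma$.

The flow is holomorphic in its initial value. Cauchy's estimate gives the Lipschitz bound on $B_\rho$.

(3) Decrease $\theta_0$ again so that (1) and (2) hold on $B_{2\rho}$. Put $t_i=s+i2^{-j}h$. Then
$$\Phi_{s,t_m}-\Phi'_{s,t_m}=\sum_{i<m}\big(\Phi_{t_{i+1},t_m}\Phi_{t_i,t_{i+1}}-\Phi_{t_{i+1},t_m}\Phi'_{t_i,t_{i+1}}\big)\Phi'_{s,t_i}.$$
By (1) and (2), each summand is $\lesssim\rho2^{-j(1+\gamma)}+(1+\rho)^2\eta$. By (2), the last piece $[t_m,t]$ adds $O(\rho2^{-j\gamma})$. ∎

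For real solutions these estimates extend to all $t\in J$ by continuity.

**Proposition 9 (coming down from infinity).** Every real solution of (4.1) with bounded initial value satisfies
$$\|u(t)\|\lesssim t^{-1/2}+N^3\qquad(0<t\le T).$$

*Proof.* Fix a small constant $\theta_1$ and put $\rho(h)=(\theta_1/h)^{1/2}$. Let $\rho(2h)\le\rho\le\rho(h)$. On $\mathcal T$ we have
$$w-\tfrac{k-1}2=(2n+1-k)(\tfrac12-a)\ge\tfrac16 .$$
So the second term of $\theta(h,\rho)$ is at most $\theta_1^2$ whenever $h\le h_0:=cN^{-6}$, where $c$ depends on $\theta_1$.

For small $\theta_1$, the function $x\mapsto x-\lambda hx^3$ is increasing on $[-\rho,\rho]$. For real $f\in B_\rho$ and $g_r=P_rf$, it follows that
$$\|P_hf+\lambda K^{1,3}f\|=\Big\|\frac1h\int_0^hP_{h-r}(g_r-\lambda hg_r^3)\,dr\Big\|\le\rho-\lambda h\rho^3 .$$
By Lemma 8(1), for dyadic $J$ of length $h\le h_0$,
$$\|\Phi_Jf\|\le\big(1-\tfrac12\lambda\theta_1+C\theta_1^2\big)\rho\le\big(1-\tfrac14\lambda\theta_1\big)\rho .$$
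Thus steps of length $h$ preserve the real balls of radii $\rho(h)$ and $\rho(2h)$. A fixed number $m$ of such steps maps the first ball into the second.

We deduce that $\|u(t)\|\le\rho(h)$ at all multiples $t\ge mh$ of any dyadic $h\le h_0$. This holds for very small $h$ because $u(0)$ is bounded. If it holds for $h$, then $\|u(2mh)\|\le\rho(2h)$, so it holds for $2h$.

For general $t$, take the largest dyadic $h\le\min(h_0,t/(m+1))$. Apply Lemma 8(2) from the last multiple of $h$ before $t$. ∎

**Proposition 10 (stability).** Let $u$ and $u'$ solve (4.1) and a second system, with real bounded data $f$ and $f'$. Suppose $\|f\|_{-a},\|f'\|_{-a}\le N$ and $\|f-f'\|_{-a}\le\eta$. Put $v(t)=u(t)-P_tf$ and $v'(t)=u'(t)-P_tf'$. Then
$$\sup_{t\le T}\|v(t)-v'(t)\|\le\omega(\eta),$$
where $\omega$ depends only on $N,T,a,\lambda$ and $\omega(\eta)\to0$ as $\eta\to0$.

*Proof.* Here constants may depend on $N$ and $T$. For $\rho_h=2Nh^{-a}$ we have $\theta(h,\rho_h)\lesssim h^{1-2a}$, because $w-(k-1)a=n(1-2a)$.

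Let $h$ be small and dyadic, and suppose $\|v(h)\|\le1$. Then $u(h)\in B_{\rho_h}$, and Lemma 8(2) gives
$$\sup_{h\le t\le2h}\|v(t)\|\le\|v(h)\|+Ch^{\gamma}.$$
Since $v(t)\to0$ as $t\to0$, we can sum these bounds starting from arbitrarily small $h$. We obtain a dyadic $h_1=h_1(N)$ such that
$$\|v(t)\|,\ \|v'(t)\|\le Ct^\gamma\le1\qquad(t\le h_1). \tag{5.3}$$

By Proposition 9, both solutions are bounded on $[h_1,T]$ by some $\rho_*(N)$. Choose a dyadic $h_2\le h_1$ with $\theta(h_2,\rho_*)\le\theta_0$.

Fix a dyadic $h_*<h_1$. Partition $[h_*,T]$ into the intervals $[h,2h]$ with $h_*\le h<h_1$, followed by intervals of length $h_2$. On each such interval $J$, with left end $s$, Lemma 8(2) and (3) give
$$\sup_J\|u-u'\|\le(1+C\theta_J)\|u(s)-u'(s)\|+o(1)\qquad(\eta\to0).$$
The product of the factors $1+C\theta_J$ is bounded independently of $h_*$, since $h^{1-2a}$ is summable over dyadic $h\le1$. Also, by (5.3),
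$$\|u(h_*)-u'(h_*)\|\le Ch_*^\gamma+\eta h_*^{-a}.$$
Using (5.3) again for $t\le h_*$, we get $\sup_{t\le T}\|v-v'\|\le Ch_*^\gamma+o(1)$. Let $\eta\to0$, and then $h_*\to0$. ∎

## 6. Proof of Theorem 1

**Convergence.** Put $f^\delta=\phi_0^\delta-X_0^\delta$, so that
$$\phi^\delta_t=X^\delta_t+P_tf^\delta+v^\delta(t).$$
By Lemma 4, the first two terms converge in probability in $C([0,T];E)$. By Propositions 6 and 10, $v^\delta$ is Cauchy in probability in $C([0,T];L^\infty)$. Interlacing two approximating sequences shows that the limit depends only on $\phi_0$.

**Markov property.** Let $\mathcal P^\delta_t$ and $\mathcal P_t$ be the transition operators of $\phi^\delta$ and $\phi$. We have just shown that, for $F\in C_b(E)$,
$$\mathcal P_t^\delta F(f_\delta)\to\mathcal P_tF(f)\qquad\text{whenever }L^\infty\ni f_\delta\to f\text{ in }E.$$
Since $L^\infty$ is dense, a diagonal argument shows that $\mathcal P_tF$ is continuous. The same convergence lets us pass to the limit in $\mathbb E[F(\phi^\delta_{s+t})\mid\mathcal F_s]=\mathcal P^\delta_tF(\phi_s^\delta)$. This proves part 1.

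**Moments and existence of $\pi$.** Part 2 follows from Propositions 6 and 9 and Fatou's lemma. Apply the same bound on $[t-1,t]$ and use Lemma 4. This gives $\sup_{t\ge1}\mathbb E\|\phi_t\|_{-b}<\infty$. The compactness in Lemma 4 and the Krylov–Bogoliubov theorem yield an invariant measure $\pi$. By the same bound, $\int\|f\|_{-a}\,d\pi\lesssim1$.

**Mixing.** Assume $P_t1=e^{-t}$. We fix $\delta$ and obtain constants independent of $\delta$. Take $T=1$, and choose $N$ so that the event $\mathcal G=\{N_\delta\le N\}$ has probability at least $1/2$. By Proposition 9, there is a constant $\rho_1$ such that, on $\mathcal G$, every real solution of (4.1) satisfies $\|u\|_\infty\le\rho_1$ on $[\frac12,1]$.

Choose a dyadic $h\le1/4$ so that $\theta=\theta(h,10\rho_1)$ is small. Put $s=1-h$ and $\beta=4\rho_1/h$. Given a solution $u$, let $\tilde u$ have the same initial value and solve (4.1) with the extra constant forcing $\beta$ on $[s,1]$.

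On a dyadic grid $(t_i)$ of $[s,1]$ with mesh $\Delta$,
$$\tilde u(t_{i+1})=\Phi_{t_i,t_{i+1}}\tilde u(t_i)+\beta(1-e^{-\Delta})+O(\Delta^2).$$
Telescope $\Phi_{t_i,t}\tilde u(t_i)$ in $i$, use the Lipschitz bound of Lemma 8(2), and let $\Delta\to0$. On $\mathcal G$, as long as $\|\tilde u\|_\infty\le9\rho_1$, this gives
$$\big\|\tilde u(t)-u(t)-\beta(1-e^{-(t-s)})\big\|_\infty\le C\theta\beta h\le\rho_1/2 .$$
This estimate implies $\|\tilde u\|_\infty\le6\rho_1$, so by continuity it holds up to time $1$. Since $\beta(1-e^{-h})\ge\frac72\rho_1$, we get $\tilde u(1)\ge2\rho_1$. Thus, on $\mathcal G$, $\tilde u(1)$ lies above every unforced solution at time $1$.

The process $X^\delta+\tilde u$ solves (1.1) with $dW$ shifted by $2^{-1/2}e^\delta\beta\,1_{[s,1]}dt$. This shift has bounded Cameron–Martin norm. Let $F:L^\infty\to[0,1]$ be continuous and increasing. The Cameron–Martin formula and Cauchy–Schwarz give, for all $f,g\in L^\infty$,
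$$\mathcal P^\delta_1F(g)\le\tfrac12+C\big(\mathcal P^\delta_1F(f)\big)^{1/2}.$$
So either $\mathcal P_1^\delta F(f)\ge(4C)^{-2}$ or $\mathcal P_1^\delta F(g)\le3/4$. In both cases
$$\mathcal P_1^\delta F(g)-\mathcal P_1^\delta F(f)\le1-c$$
for a constant $c>0$.

By the comparison principle, $\mathcal P_t^\delta$ preserves the class of continuous increasing functions. Iterating, and letting $\delta\to0$, we obtain
$$|\mathcal P_tF(g)-\mathcal P_tF(f)|\le(1-c)^{\lfloor t\rfloor}\qquad(f,g\in E)$$
for every continuous increasing $F:E\to[0,1]$. Integration against $\pi$ gives the stated rate.

**Uniqueness.** All invariant measures therefore agree on the functions
$$F(f)=\prod_{i=1}^m\psi_i(\langle f,g_i\rangle), \tag{6.1}$$
where $\psi_i:\mathbb R\to[0,1]$ is continuous and increasing, and $g_i\in P_1(L^2_+)$. The functionals $\langle\cdot,g\rangle$ with $g\in P_1(L^2_+)$ are continuous and separate the points of the separable space $E$. So the functions (6.1) determine a probability measure. ∎

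## 7. Proof of Theorem 2 and Corollary 3

**Uniform approximation.** By ellipticity and the Löwner–Heinz inequality,
$$\|f\|_{H^{-2/3}}^2\lesssim\langle f,(1-L_A)^{-2/3}f\rangle=c\int_0^\infty r^{-1/3}\|P_rf\|_2^2\,dr\lesssim\|f\|_{-a}^2, \tag{7.1}$$
since $\frac13+2a<1$. The constants in (7.1), Lemma 4, and Propositions 6 and 10 depend on the coefficient only through its ellipticity bounds. Hence
$$\lim_{\delta\to0}\ \sup_{B\in\{A,A_1,A_2,\dots\}}\mathbb E\Big[1\wedge\sup_{t\le T}\|\phi^{B,\delta}_t-\phi_t^B\|_{H^{-1}}\Big]=0. \tag{7.2}$$

**Fixed $\delta$.** The resolvents are self-adjoint and uniformly bounded from $L^2$ to $H^1$. Their strong convergence is therefore norm convergence. It follows that $P^n_t\to P_t$ in norm on $L^2$ for each $t>0$, and strongly, uniformly in $t\in[0,T]$.

The Hilbert–Schmidt norms of $P^n_{t/2}$ are bounded in $n$, so $p^n_t\to p_t$ in $L^2(\mathbb T^3\times\mathbb T^3)$. Dominated convergence has two consequences.

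- The counterterms $c_1^{n,\delta}$ and $c_2^{n,\delta}$ converge in $L^1$. They are uniformly bounded, so they also converge in $L^2$.
- $X^{n,\delta}_t\to X^\delta_t$ in $L^2(\Omega\times\mathbb T^3)$ for each $t$. By the uniform Kolmogorov bound in the proof of Lemma 4, the convergence holds in probability in $C([0,T];L^2)$.

By Lemma 4 and comparison with constants, the supremum norms of $X^{n,\delta}$ and $u^{n,\delta}$ are tight in $n$. Gronwall's lemma in $L^2$, applied to the mild form of (4.1), gives $\phi^{A_n,\delta}\to\phi^{A,\delta}$ in probability in $C([0,T];L^2)$. Together with (7.2), this proves both statements about the dynamics.

**Invariant measures.** By (7.1) and the moment bound in Section 6, the measures $\pi^{A_n}$ are tight on $H^{-1}$. Take $F$ as in (6.1), now with smooth $g_i\ge0$. By Theorem 1(3),
$$|\pi^{A_n}(F)-\pi^A(F)|\le2Ce^{-ct}+|\mathbb EF(\phi_t^{A_n})-\mathbb EF(\phi_t^A)| .$$
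Let $n\to\infty$ and then $t\to\infty$. These functions determine measures on $H^{-1}$, so $\pi^{A_n}\to\pi^A$. ∎

**Proof of Corollary 3.** By the theorem of Kozlov and Papanicolaou–Varadhan, almost surely $A(\cdot/\varepsilon)$ H-converges on $(0,1)^3$ to a constant matrix $\bar A$ [JKO, Chapter 7]. H-convergence implies weak convergence of the fluxes for any $H^1$-weakly convergent sequence of solutions with $L^2$-convergent right-hand sides, whatever the boundary conditions [JKO, Chapter 5].

The functions $(1-L_{A(\cdot/\varepsilon)})^{-1}f$ are bounded in $H^1(\mathbb T^3)$. By the convergence of fluxes, every weak limit solves $(1-L_{\bar A})u=f$ on $\mathbb T^3$. So the resolvents converge strongly in $L^2$, and Theorem 2 applies. ∎
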